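\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\bM}{\mathbf M}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title[Michel's conjecture for generic metrics]{Michel's conjecture for generic metrics, and travel time tomography of anisotropic elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}

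\begin{document}

\begin{abstract}
We prove that in every dimension $n\ge3$ a $C^\infty$-generic simple Riemannian metric is boundary rigid. The competing metric is arbitrary, and no curvature or foliation condition is imposed. By a related argument, a generic three-dimensional elastic medium of class $C^k$, $8\le k<\infty$, with simple $qP$ ray geometry is determined by its $qP$ travel times. This holds for all $21$ components of the density-normalized stiffness tensor, and there is a corresponding result for transversely isotropic media. We also prove the conjecture of de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado that a generic stiffness tensor is determined by its slowness polynomial.
\end{abstract}

\maketitle

\section{Introduction}

Travel time tomography asks whether the travel times of waves between boundary points determine the medium inside. We treat both the Riemannian and the elastic form of this question. Throughout, $n\ge3$, and $M\subset\R^n$ is a compact smooth domain diffeomorphic to a ball.

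\subsection{Boundary rigidity}
A Riemannian or Finsler metric is \emph{simple} if the boundary is strictly convex and all geodesics are minimizing and free of conjugate points. Every simple Riemannian manifold is diffeomorphic to a ball. A smooth Riemannian metric $g$ on $M$ is \emph{boundary rigid} if every smooth compact connected Riemannian manifold with the same boundary and the same distances between boundary points is isometric to $(M,g)$, by an isometry fixing the boundary. Michel \cite{Mi} conjectured that all simple metrics are boundary rigid.

Pestov and Uhlmann \cite{PU} proved the conjecture for surfaces. For $n\ge3$ it is open; see \cite{Hess} for a recent account. The main known results are these.
\begin{itemize}
\item Uniqueness holds within a conformal class (Mukhometov and Romanov \cite{MR}).
\item Domains in Euclidean space \cite{Gr}, in the open hemisphere \cite{Mi} and in negatively curved symmetric spaces \cite{BCG} are rigid. So are metrics close to a flat or a hyperbolic one (Burago and Ivanov \cite{BI1,BI2}).
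\item Simple metrics admitting a strictly convex foliation are rigid (Stefanov, Uhlmann and Vasy \cite{SUV}). Not every simple metric admits one \cite{NoFol}.
\item A generic simple metric is \emph{locally} rigid, that is, rigid among nearby metrics (Stefanov and Uhlmann \cite{SU05}). They also obtain uniqueness for an open dense set of \emph{pairs} of metrics. Neither statement excludes a distant competitor for any given metric.
\end{itemize}

We prove global rigidity for generic metrics, in the sense of both category and probability. Call $u=\sum_i\xi_ie_i$ an \emph{admissible random function} if the $\xi_i$ are independent real random variables with densities, the series converges almost surely in $C^\infty(M)$, and for every open ball $B\subset M$ the span of the $e_i$ contains a $C^2$-dense subset of $C_c^\infty(B)$. One may take suitable test functions $e_i$ and Gaussian $\xi_i$ with rapidly decreasing variances.

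\begin{main}\label{A}
Let $n\ge3$. The set $\mathcal N$ of smooth simple Riemannian metrics on $M$ that are not boundary rigid is meagre in the $C^\infty$ topology. Moreover, for every smooth metric $g$:
\begin{enumerate}
\item the set $\{u: e^{2u}g\in\mathcal N\}$ is meagre in $C^\infty(M)$;
\item if $u$ is an admissible random function, then $e^{2u}g\notin\mathcal N$ almost surely.
\end{enumerate}
\end{main}

In particular, every simple metric is a $C^\infty$ limit of boundary rigid metrics in its own conformal class.

\subsection{Anisotropic elasticity}
Let $n=3$. Let $\mathbb A$ be the $21$-dimensional space of real tensors with $a_{ijkl}=a_{jikl}=a_{klij}$; physically, $a$ is stiffness divided by density. The Christoffel matrix and the slowness polynomial of $a$ are
\[
\Gamma_a(\xi)_{ik}=\sum_{j,l}a_{ijkl}\xi_j\xi_l,\qquad P_a(\xi,\tau)=\det\big(\tau^2I-\Gamma_a(\xi)\big).
\]
Let $G_a(\xi)$ be the largest eigenvalue of $\Gamma_a(\xi)$. Suppose that $a$ is positive definite on symmetric matrices and that $G_a(\xi)$ has multiplicity one for all real $\xi\neq0$. Then $G_a$ is smooth for $\xi\ne0$. Its Hessian is positive definite, because $G_a$ is a maximum of positive definite quadratic forms. A field of such tensors therefore defines a Finsler metric $F_a$, dual to $\sqrt{G_a}$. Its boundary distances are the \emph{$qP$ travel times}. Let $\mathcal A^k\subset C^k(M;\mathbb A)$ be the open set of such fields for which $F_a$ is simple.

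A transversely isotropic tensor is given by an axis $\pm e$, $|e|=1$, and five parameters $a_{11},a_{33},a_{55},a_{66},a_{13}$. As in \cite{HUV,Z1}, put
\[
E^2=(a_{11}-a_{55})(a_{33}-a_{55})-(a_{13}+a_{55})^2 .
\]
The wave speeds depend on $a_{13}$ only through $E^2$, and only the $qSH$ speed depends on $a_{66}$. Let $\mathcal T^k\subset C^k(M;S^2\times\R^5)$ be the open set of parameter fields that satisfy $a_{11},a_{33}>a_{55}$ and whose tensor lies in $\mathcal A^k$.

For transversely isotropic media, de Hoop, Uhlmann and Vasy \cite{HUV} recover the axis, $a_{55}$ and $a_{66}$ from $qSH$ data, under convex foliation and integrability assumptions. They, and Zou \cite{Z1,Z2}, recover one or two of $a_{11},a_{33},E^2$ when the others are known or functionally related to them. These results need a convex foliation, or a difference of small width of support. For general anisotropy, the dynamic Dirichlet-to-Neumann map is known to determine piecewise constant media under suitable hypotheses \cite{HNZ}, and the boundary values of generic pairs of smooth media \cite{ISSW}.

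\begin{main}\label{B}
Let $n=3$ and $8\le k<\infty$.
\begin{enumerate}
\item For $a$ in a residual subset of $\mathcal A^k$, every $\tilde a\in\mathcal A^k$ with the same $qP$ travel times equals $a$.
\item For $a$ in a residual subset of $\mathcal T^k$, every $\tilde a\in\mathcal T^k$ with the same $qP$ travel times has the same axis and the same $a_{11},a_{33},a_{55},E^2$. If in addition the two $qSH$ metrics are simple and have the same boundary distances, then $a_{66}$ agrees too.
\end{enumerate}
\end{main}

Part (2) answers the uniqueness question of \cite{HUV,Z1} for generic media, with no parameter known in advance. Part (1) rests on the following algebraic theorem. Its case $A=I$ was conjectured by de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV}, who proved the two-dimensional analogue.

\begin{main}\label{C}
The following holds for all $a$ outside a proper algebraic subset of $\mathbb A\otimes\C$. The polynomial $P_a$ is irreducible. If $\tilde a\in\mathbb A\otimes\C$ and $A\in GL_3(\C)$ satisfy $P_{\tilde a}(\xi,\tau)=P_a(A\xi,\tau)$, then $A^TA$ is a scalar matrix. If moreover $A=I$, then $\tilde a=a$.
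\end{main}

\subsection{Method and scope}
The first variation of the boundary distance is a ray transform. It can oscillate rapidly only in codirections conormal to the family of rays through some point (compare \cite{GS}). We show that for $n\ge3$ these codirections, together with the boundary distances, determine the metric. So if two non-isometric metrics have the same data, the first has perturbations that the second cannot follow. A stability estimate shows that this situation has positive codimension, and countably many such local statements cover all competitors. The scheme is analogous to the principle that variational Torelli implies generic Torelli \cite{CDT}.

We do not prove Michel's conjecture for every simple metric, nor that the rigid metrics contain an open dense set. The proof of Theorem \ref{B} replaces the stability estimate by the limited smoothness of a generic $C^k$ field. It gives no information about $C^\infty$ elastic media.

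\section{Simple metrics}

Let $k\ge2n+2$ be an integer or $\infty$. A \emph{Finsler metric of class $k$} is a positive function $F$ on $M\times(\R^n\setminus0)$ such that $F(z,tv)=|t|F(z,v)$, the matrix $\partial_v^2F^2$ is positive definite, and $\partial_z^\alpha\partial_v^\beta F$ is continuous for $|\alpha|\le k$ and \emph{all} $\beta$. We use the metrizable topology of uniform convergence of these derivatives on $M\times S^{n-1}$. We write $|F|_1$ for the supremum there of the derivatives with $|\alpha|\le1$ and $|\beta|\le2$. A Riemannian metric $g$ is identified with $F=|v|_g$. Metrics are extended to a neighbourhood of $M$ by a fixed continuous linear extension operator, applied to $g$ in the Riemannian case. ``Isometric'' always means isometric by a diffeomorphism fixing $\partial M$ pointwise.

We use the standard properties of simple metrics (see \cite{PSU} for the Riemannian case; the Finsler case is the same). Simplicity is an open condition and persists on slightly larger domains. Each exponential map is a $C^1$ diffeomorphism, of class $C^{k-1}$ away from the origin, and depends continuously on $F$. Put
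\[
Y=\{(x,y)\in\partial M\times\partial M: x\ne y\}.
\]
For $q=(x,y)\in Y$, the geodesic $\gamma_q=\gamma_q^F$ from $x$ to $y$ is called a \emph{chord}. It meets $\partial M$ only at its ends, and transversally. We write $d_F(q)$ for its length. If $f(z,v)$ is positively $1$-homogeneous in $v$, then $\int_\gamma f=\int f(\gamma,\dot\gamma)\,dt$ does not depend on the parametrization.

\begin{lemma}\label{quad}
Uniformly for $F,F'$ near a given simple metric, and for $q\in Y$,
\[
d_{F'}(q)=\int_{\gamma_q^F}F'+O\big(|F'-F|_1^2\big).
\]
\end{lemma}

\begin{proof}
Put $\epsilon=|F'-F|_1$ and $\ell=d_{F'}(q)$. Parametrize $\gamma=\gamma_q^F$ and $\gamma'=\gamma_q^{F'}$ on $[0,1]$ as geodesics. Their speeds are $O(\ell)$. The right sides of the two geodesic equations are Lipschitz, and at such speeds they differ by $O(\epsilon\ell^2)$. By Gronwall's inequality, the $F'$-geodesic with the initial velocity of $\gamma$ is $O(\epsilon\ell^2)$-close to $\gamma$ in $C^1$. The inverse exponential maps are uniformly Lipschitz, so $\|\gamma-\gamma'\|_{C^1}=O(\epsilon\ell^2)$. The curve $\gamma'$ is critical for the $F'$-energy, whose integrand is $C^{1,1}$. Hence
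\[
\ell^2\le\Big(\int_\gamma F'\Big)^2\le\int_0^1F'(\gamma,\dot\gamma)^2dt\le\ell^2+O(\epsilon^2\ell^4).\qedhere
\]
\end{proof}

For a function $u$ on $M$ put $X_Fu(q)=\int_{\gamma_q}uF$. For small $u$, Lemma \ref{quad} gives
\begin{equation}\label{conf}
d_{e^uF}=d_F+X_Fu+O(\|u\|_{C^1}^2).
\end{equation}

Let $\Omega$ be $M\times S^{n-1}$ with the vectors tangent to $\partial M$ removed. Let $\pi_F:\Omega\to Y$ send $(z,v)$ to the ends of the chord through $z$ with direction $v$. This is a proper $C^{k-1}$ submersion. Together with Euclidean arclength along chords, it gives coordinates on $\Omega$. Fix a smooth positive density $dq$ on $Y$. Changing variables, we get
\begin{equation}\label{fubini}
\int_Yw(q)\Big(\int_{\gamma_q}f\Big)dq=\int_M\int_{S^{n-1}}f(z,v)\,w(\pi_F(z,v))\,J_F(z,v)\,dv\,dz
\end{equation}
for $w\in C_c(Y)$, with a positive Jacobian $J_F\in C^{k-2}(\Omega)$. For each $z$ the map $\pi_F(z,\cdot)$ is an embedding. Its image $\Sigma_z\subset Y$ is the $(n-1)$-dimensional family of chords through $z$.

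\section{Probes}

\begin{definition}
A \emph{probe} is a pair of real functions $\chi\in C_c^\infty(Y)$, $\varphi\in C^\infty(Y)$. It defines the functionals
\[
T_\lambda w=\int_Yw\,\chi\, e^{i\lambda\varphi}\,dq,\qquad\lambda\ge1 .
\]
Let $F$ be simple. A \emph{stationary point} is a point of $\pi_F^{-1}(\supp\chi)$ at which $\partial_v(\varphi\circ\pi_F)=0$. The probe is \emph{blind} for $F$ if it has no stationary point. It is \emph{focused} for $F$ if there is an interior point $z_0$ over which there is exactly one stationary point $(z_0,v_0)$, and at that point
\[
\chi\circ\pi_F\neq0,\qquad\det\partial_v^2(\varphi\circ\pi_F)\neq0,\qquad\zeta_0:=\partial_z(\varphi\circ\pi_F)\ne0 .
\]
Here $v$-derivatives are taken along $S^{n-1}$.
\end{definition}

For fixed $\chi$, both properties are stable under small changes of $F$ and $\varphi$. The following proposition is the geometric basis of Theorems \ref{A} and \ref{B}.

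\begin{proposition}\label{geom}
Let $n\ge3$, and let $F,\tilde F$ be simple of class $k$ with $d_F=d_{\tilde F}$ on $Y$. Then either they are isometric by a $C^{k-1}$ diffeomorphism, or some probe is focused for $F$ and blind for $\tilde F$. The probe can be taken from a fixed countable family.
\end{proposition}

\begin{proof}
Write $d,\tilde d$ for the two distance functions on $M\times M$. The variable $x$ ranges over $\partial M$, and $x$-derivatives are taken in a chart of $\partial M$. Chords have unit speed.

\emph{Step 1: a monotone family of matrices.} Fix $q=(x,y)$ and $\ell=d(x,y)$. Define symmetric $(n-1)\times(n-1)$ matrices
\[
H(t)=(\partial_x^2d)(x,\gamma_q(t)),\qquad\tilde H(t)=(\partial_x^2\tilde d)(x,\tilde\gamma_q(t)),\qquad0<t\le\ell .
\]
Note that $H(\ell)=\tilde H(\ell)$. Let $G(z,\xi)$ be the square of the norm dual to $F$, and let $p=\partial_zd(x,z)$. Then $G(z,p)=1$ and $\dot\gamma_q=\frac12\partial_\xi G(z,p)$. There are no conjugate points and chords are transversal to $\partial M$, so $\partial_xp$ has rank $n-1$. Differentiating $G(z,p)=1$ once and twice in $x$ gives
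\begin{equation}\label{mono}
\dot\gamma_q\cdot\partial_xp=0,\qquad H'(t)=\dot\gamma_q\cdot\partial_x^2p=-\tfrac12(\partial_xp)^T(\partial_\xi^2G)(\partial_xp)<0 .
\end{equation}
The same holds for $\tilde F$.

\emph{Step 2: construction of a probe.} Use $x$ and $\eta=\partial_xd(x,y)$ as local coordinates on $Y$. They are the same for both metrics. If $z=\gamma_q(t)$ with $t>0$, then near $q$ the manifold $\Sigma_z$ is the graph $\eta=\partial_xd(x,z)$. So $T_q\Sigma_z$ is the graph of $H(t)$. For $t=0$ it is the space $\{dx=0\}$. The same description holds for $\tilde\Sigma_z$.

Suppose that for some $q$, some $t\in(0,\ell)$ and some $w\in\R^{n-1}\setminus0$ we have
\begin{equation}\label{miss}
\tilde H(s)w\ne H(t)w\quad\text{for all }s\in(0,\ell].
\end{equation}
Put $z_0=\gamma_q(t)$ and $\sigma=H(t)w\cdot dx-w\cdot d\eta$. The covector $\sigma$ annihilates $T_q\Sigma_{z_0}$. It does not annihilate $T_q\tilde\Sigma_z$ for any $z$ on $\tilde\gamma_q$, ends included. Choose $\varphi$ with $d\varphi(q)=\sigma$ such that the critical point $q$ of $\varphi|_{\Sigma_{z_0}}$ is nondegenerate. Choose $\chi$ with $\chi(q)\ne0$ and sufficiently small support. The probe is blind for $\tilde F$, because $\pi_{\tilde F}$ is proper. It is focused for $F$ at $z_0$; here $\zeta_0\ne0$ because $\sigma\neq0$ and $\pi_F$ is a submersion. We can take $\chi$ from a fixed countable family of bump functions, and then perturb $\varphi$ into a fixed countable dense subset of $C^\infty(Y)$.

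\emph{Step 3: the remaining case.} Now assume that \eqref{miss} never holds. Fix $q$ and $t\in(0,\ell)$. Then $\R^{n-1}$ is the union over $s$ of the kernels of $\tilde H(s)-H(t)$. By \eqref{mono}, the ordered eigenvalues of this matrix are strictly decreasing in $s$, so only finitely many of the kernels are nonzero. One of them must be all of $\R^{n-1}$. Thus $\tilde H(s)=H(t)$ for a unique $s$, and $s<\ell$ because $\tilde H(\ell)=H(\ell)<H(t)$. The value of $s$ does not depend on the chart, since the first $x$-derivatives of the two distances agree.

Fix an interior point $z$. For $x\in\partial M$, let $q(x)$ be the $F$-chord that starts at $x$ and passes through $z$. Let $s(x)$ be the value just found for $t=d(x,z)$. It is $C^1$ in $x$, by the implicit function theorem applied to $\tr\tilde H(s)=\tr H(t)$. Let $Z(x)$ and $V(x)$ be the position and velocity of $\tilde\gamma_{q(x)}$ at time $s(x)$. Then
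\[
(\partial_x\tilde d)(x,Z(x))=\partial_xd(x,z),\qquad(\partial_x^2\tilde d)(x,Z(x))=\partial_x^2d(x,z).
\]
Differentiate the first identity and subtract the second. This gives $(\partial_z\partial_x\tilde d)\,dZ=0$. By \eqref{mono} and the rank statement before it, $dZ$ takes values in $\R V$. Put $b(x)=\tilde d(x,Z(x))-d(x,z)$. Then $db=\partial_z\tilde d\cdot dZ$ and $\partial_z\tilde d\cdot V=1$, so
\[
dZ=V\,db .
\]
Suppose $db\ne0$ somewhere. In local coordinates that include $b$, the point $Z$ depends only on $b$. Hence so does $V=\partial Z/\partial b$. But $(Z,V)$ determines $x$, the starting point of its chord. This contradicts $\dim\partial M\ge2$.

Since $\partial M$ is connected, $b$ and $Z$ are constant. Write $Z=\psi(z)$. If the $F$-chord $(x,y)$ contains $z$, then the $\tilde F$-chord $(x,y)$ contains $\psi(z)$. By reversibility,
\[
2b=\tilde d(x,\psi(z))+\tilde d(y,\psi(z))-d(x,z)-d(y,z)=\tilde d(x,y)-d(x,y)=0 .
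\]
Put $\psi=\mathrm{id}$ on $\partial M$. We have shown that $\psi(\gamma_q(t))=\tilde\gamma_q(t)$ for all $q$ and $t$. For each fixed $x$, the maps $(y,t)\mapsto\gamma_{(x,y)}(t)$ and $(y,t)\mapsto\tilde\gamma_{(x,y)}(t)$ are $C^{k-1}$ diffeomorphisms from the same set $\{0<t\le d(x,y)\}$ onto $M\setminus\{x\}$. So $\psi$ is a $C^{k-1}$ diffeomorphism. It maps unit speed chords to unit speed chords, so it is an isometry.
\end{proof}

A focused probe detects concentrated conformal perturbations. Put
\[
\nu=n+\frac{n-1}2,\qquad\beta_\lambda(z)=\beta(\lambda(z-z_0)),\qquad\hat\beta(\zeta)=\int\beta(z)e^{iz\cdot\zeta}dz .
\]

\begin{lemma}\label{focus}
Let a probe be focused for $F$ at $z_0$. For each integer $j\ge1$ there is $c_j>0$ such that
\[
\lim_{\lambda\to\infty}\lambda^\nu\,|T_{j\lambda}X_F\beta_\lambda|=c_j|\hat\beta(j\zeta_0)|,\qquad\beta\in C_c^\infty(\R^n).
\]
The convergence is uniform on bounded subsets of any finite-dimensional space of $\beta$.
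\end{lemma}

\begin{proof}
By \eqref{fubini}, $T_\mu X_Fu=\int uK_\mu\,dz$, where
$K_\mu(z)=\int_{S^{n-1}}\big((\chi e^{i\mu\varphi})\circ\pi_F\big)FJ_F\,dv$.
Over each $z$ near $z_0$ there is exactly one stationary point, and it is nondegenerate. Stationary phase gives, uniformly for such $z$,
\[
K_\mu(z)=\mu^{-(n-1)/2}e^{i\mu\theta(z)}\big(b(z)+o(1)\big).
\]
Here $b$ is continuous, $b(z_0)\ne0$, and the critical value $\theta$ is $C^1$ with $d\theta(z_0)=\zeta_0$. (We use \cite[Theorem 7.7.5]{Ho} with remainder $O(\mu^{-l})$, $l=\lfloor(n+1)/2\rfloor$. It requires a $C^{3l+1}$ phase and a $C^{2l}$ amplitude, which $k\ge2n+2$ provides.) Take $\mu=j\lambda$ and $u=\beta_\lambda$, and substitute $z=z_0+z'/\lambda$.
\end{proof}

For a smooth simple Riemannian metric $h$ and a symmetric $2$-tensor $f$, put $I_hf(q)=\int f(\dot\gamma_q,\dot\gamma_q)\,dt$, with $\gamma_q$ of unit speed. Suppose a probe is blind for $h_0$. Apply \eqref{fubini} to $f(v,v)/|v|_h$ and integrate by parts $L$ times in $v$. This gives
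\begin{equation}\label{blind}
|T_\lambda I_hf|\le C_L\lambda^{-L}\|f\|_{L^2},
\end{equation}
uniformly for $h$ in a $C^\infty$ neighbourhood of $h_0$ that depends on $L$.

\section{Lipschitz stability modulo finitely many parameters}

In this section $h_0$ is an arbitrary smooth simple Riemannian metric. We assume nothing about the kernel of $I_{h_0}$. All metrics are smooth, and neighbourhoods are taken in $C^\infty$. Let $\delta$ and $d^s$ be the divergence and the symmetrized covariant derivative of $h_0$. The first lemma is the slice theorem of Croke, Dairbekov and Sharafutdinov \cite{CDS}.

\begin{lemma}\label{slice}
For every neighbourhood $\cW$ of $h_0$ there is a neighbourhood $\cV$ of $h_0$ such that each metric in $\cV$ is isometric to some $h\in\cW$ with $\delta h=0$.
\end{lemma}

\begin{proof}
The set $\cW$ contains all smooth metrics in some $C^m$ ball about $h_0$, with $m\ge2$. Consider the map $(V,h_1)\mapsto\delta\big((\mathrm{id}+V)^*h_1\big)\in C^{m-1,1/2}$, where $h_1\in C^{m+3}$, $V\in C^{m+1,1/2}$ and $V|_{\partial M}=0$. It is $C^1$ and vanishes at $(0,h_0)$. Its $V$-derivative there is $2\delta d^s$ with Dirichlet conditions, which is an isomorphism. The implicit function theorem gives a small zero $V$ for each $h_1$ near $h_0$. The equation for $V$ is a strongly elliptic quasilinear Dirichlet problem, so $V$ is smooth when $h_1$ is.
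\end{proof}

The next lemma refines the stability arguments of \cite{SU04,SU05,St}. What matters is that it is linear in $w$.

\begin{lemma}\label{stab}
Let $K\subset Y$ be compact. There are a neighbourhood $\cW$ of $h_0$, bounded in $C^1$, a bounded linear map $\Pi:L^2\to\R^D$ and a constant $C$ with the following property. Let $h,h'\in\cW$, and suppose $f=h'-h$ satisfies $\delta f=0$. Then
\begin{equation}\label{lin}
\|d_{h'}-d_h-\tfrac12I_hf\|_\infty\le C\|f\|_{C^1}^2\le C^2\|f\|_{L^2}^{5/3},
\end{equation}
and for every $w\in C^2(Y)$ supported in $K$,
\begin{equation}\label{lip}
\|f\|_{L^2}\le C\big(\|w\|_{C^2}+|\Pi f|+\|d_{h'}-d_h-w\|_\infty^{1/5}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $m>3n+6$, Sobolev embedding and interpolation give
\begin{equation}\label{interp}
\|f\|_{C^1}\le C\|f\|_{L^2}^{5/6}\|f\|_{C^m}^{1/6}.
\end{equation}
With Lemma \ref{quad} and Taylor expansion of the length integrand, this proves \eqref{lin}.

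Take smooth domains $M\Subset M_1\Subset M_2\Subset M_3$ such that $(M_3,h)$ is simple for $h$ near $h_0$. The tensor $f$ is extended by zero. For a bounded function $w$ on $Y$ and $z\in M_3$, put
\[
I_h^*w(z)=\int_{|v|_h=1}v^\flat\otimes v^\flat\;w(q(z,v))\,dS(v).
\]
Here $q(z,v)$ is the chord in which the geodesic through $(z,v)$ meets $M$, and the integrand is zero if there is none. Chords in $K$ are uniformly transversal to $\partial M$, so $q(z,v)$ is smooth where it lies in $K$. Hence, uniformly in $h$,
\begin{equation}\label{back}
\|I_h^*w\|_{L^\infty}\le C\|w\|_\infty,\qquad\|I_h^*w\|_{C^2(M_2)}\le C\|w\|_{C^2}\quad\text{if }\supp w\subset K .
\end{equation}

We use the following facts about $N_h=I_h^*I_h$ from \cite{SU04} and \cite[Section 2]{SU05}. It is the restriction, to tensors supported in $M$, of a classical pseudodifferential operator of order $-1$ in the interior of $M_3$. The kernel of its principal symbol at $\zeta\ne0$ consists exactly of the symmetric products $\zeta\odot v$. Its Schwartz kernel is $|z-z'|^{1-n}$ times a smooth function of $z$, $|z-z'|$ and $(z-z')/|z-z'|$. This function is given explicitly by the distance function of $h$ \cite[(2.1)]{SU05}, and so depends continuously on $h\in C^\infty$. In particular, for each $s$ the operator $N_h$, from $H^s$ tensors supported in $M$ to $H^{s+1}(M_2)$, is norm continuous in $h$.

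\emph{The linear estimate.} By the description of the symbol, there are pseudodifferential operators $\mathsf A,\mathsf B,\mathsf R$ of orders $1,-1,-1$, with kernels supported near the diagonal, such that
\[
f=\mathsf AN_{h_0}f+d^sv+\mathsf Rf\quad\text{on }M_1,\qquad v=\mathsf Bf .
\]
Put $\rho=\|N_{h_0}f\|_{H^1(M_2)}+\|f\|_{H^{-1}(\R^n)}$. The $L^2(M_1)$ norms of $\mathsf AN_{h_0}f$, $\mathsf Rf$ and $v$ are at most $C\rho$. Since $f=0$ on $M_1\setminus M$, Korn's inequality gives $\|v\|_{H^1(M_1\setminus M)}\le C\rho$. Extend $v|_{M_1\setminus M}$ to $v_1$ with $\|v_1\|_{H^1(M_1)}\le C\rho$. Then $v-v_1\in H_0^1(M)$, so $\delta f=0$ implies $\langle f,d^s(v-v_1)\rangle=0$. Therefore
\[
\|f\|_{L^2}^2=\langle f,\mathsf AN_{h_0}f+d^sv_1+\mathsf Rf\rangle\le C\rho\|f\|_{L^2}.
\]
The inclusion $L^2(M)\to H^{-1}(\R^n)$ is compact. So for any $\epsilon>0$ there is a finite rank map $\Pi$ with $\|f\|_{H^{-1}}\le\epsilon\|f\|_{L^2}+|\Pi f|$. We absorb the $\epsilon$ term, and then the difference $N_h-N_{h_0}$. For $h$ near $h_0$ this gives
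\begin{equation}\label{ell}
\|f\|_{L^2}\le C\big(\|N_hf\|_{H^1(M_2)}+|\Pi f|\big).
\end{equation}

\emph{The nonlinear estimate.} Put $\alpha=\|f\|_{C^1}$, $\omega=\|w\|_{C^2}$ and $e=\|d_{h'}-d_h-w\|_\infty$. We may assume that all three are at most $1$. Let $r=N_hf-2I_h^*w$. By \eqref{lin} and \eqref{back}, $\|r\|_{L^2(M_2)}\le C(\alpha^2+e)$. Extension by zero is bounded from $C^1(M)$ to $H^{1/4}(\R^n)$, so also $\|r\|_{H^{5/4}(M_2)}\le C(\alpha+\omega)$. By interpolation and Young's inequality,
\[
\|r\|_{H^1(M_2)}\le C(\alpha^2+e)^{1/5}(\alpha+\omega)^{4/5}\le C(\alpha^{6/5}+\omega+e^{1/5}).
\]
Now \eqref{ell} and \eqref{back} give $\|f\|_{L^2}\le C(\alpha^{6/5}+\omega+e^{1/5}+|\Pi f|)$. By \eqref{interp}, $\alpha^{6/5}\le C\|f\|_{L^2}\|f\|_{C^m}^{1/5}$. This term is absorbed once $\cW$ is small.
\end{proof}

\section{Proof of Theorem \ref{A}}

Fix the sequence $(e_i)$ of an admissible random function.

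\begin{proposition}\label{local}
Let $g_0,h_0$ be non-isometric smooth simple Riemannian metrics with $d_{g_0}=d_{h_0}$. There are neighbourhoods $\cU$ of $g_0$ and $\cV$ of $h_0$, a closed set $S$ of smooth metrics, and a finite-dimensional space $\cE\ne0$ in the span of the $e_i$, such that:
\begin{enumerate}
\item if $g\in\cU$, $h\in\cV$ and $d_g=d_h$, then $g\in S$;
\item for every smooth metric $g$, the set $\{u\in\cE:e^{2u}g\in S\}$ has Lebesgue measure zero in $\cE$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition \ref{geom}, some probe is focused for $g_0$ at a point $z_0$ and blind for $h_0$. Fix a ball $B$ about $z_0$ whose closure lies in the interior of $M$. Fix a compact set $K\subset Y$ that contains all chords meeting $B$, for all metrics near $g_0$. Fix an integer $L>\nu+2$. Take $\cW,\Pi,D$ from Lemma \ref{stab}, and shrink $\cW$ so that \eqref{blind} holds on it. Take $\cV$ from Lemma \ref{slice}. Let $\mathcal Z$ be the closure of
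\[
\{(g,\Pi h):\ h\in\cW,\ \delta h=0,\ d_g=d_h\}
\]
in the product of the space of smooth metrics with $\R^D$. The second coordinate is bounded on $\mathcal Z$, so the projection $S'$ of $\mathcal Z$ to the first factor is closed. It contains every $g$ such that $d_g=d_h$ for some $h\in\cV$.

\emph{Step 1: an upper bound from $h_0$.} Let $(g,\kappa),(g',\kappa')\in\mathcal Z$. Suppose that $w=d_{g'}-d_g$ is $C^2$ and supported in $K$. We claim that
\begin{equation}\label{upper}
|T_\mu w|\le C_1\big(\mu^{-L}\Theta+\Theta^{5/3}\big)\quad\text{for all }\mu\ge1,\qquad\Theta=\|w\|_{C^2}+|\kappa'-\kappa|,
\end{equation}
where $C_1$ depends only on the choices made so far.

Indeed, there are divergence free $h_i,h_i'\in\cW$ with $d_{h_i}\to d_g$ and $d_{h_i'}\to d_{g'}$ uniformly, and with $\Pi h_i\to\kappa$ and $\Pi h_i'\to\kappa'$. Put $f_i=h_i'-h_i$. By \eqref{lip}, $\limsup\|f_i\|_{L^2}\le C\Theta$. By \eqref{lin} and \eqref{blind},
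\[
|T_\mu(d_{h_i'}-d_{h_i})|\le C\big(\mu^{-L}\|f_i\|_{L^2}+\|f_i\|_{L^2}^{5/3}\big).
\]
Letting $i\to\infty$ proves \eqref{upper}.

\emph{Step 2: a lower bound from $g_0$.} Since $\zeta_0\neq0$, the functions $\cos(jz\cdot\zeta_0)$, $1\le j\le D+1$, are linearly independent. So there is a $(D+1)$-dimensional space $\cE_0$ of real test functions on which the map $\beta\mapsto(\hat\beta(j\zeta_0))_{j=1}^{D+1}$ is injective. Fix a norm on $\cE_0$, and put
\[
\|w\|_*=\max_{1\le j\le D+1}(j\lambda)^L|T_{j\lambda}w| .
\]
For large $\lambda$ and all $\beta\in\cE_0$, the function $\beta_\lambda$ is supported in $B$, and Lemma \ref{focus} gives $\|X_{g_0}\beta_\lambda\|_*\ge c\lambda^{L-\nu}|\beta|$. On the other hand, $\|X_{g_0}\beta_\lambda\|_{C^2}\le C\lambda^2|\beta|$. Since $L-\nu>2$, we can fix $\lambda$ so large that $\cE=\{\beta_\lambda:\beta\in\cE_0\}$ satisfies
\begin{equation}\label{strict}
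\|X_{g_0}u\|_*>4C_1\|X_{g_0}u\|_{C^2}>0\qquad\text{for all }u\in\cE\setminus0 .
\end{equation}
This persists under $C^2$-small changes of a basis of $\cE$ within $C_c^\infty(B)$. So we may replace $\cE$ by a $(D+1)$-dimensional subspace of $C_c^\infty(B)$ that lies in the span of the $e_i$. Fix a norm $|\cdot|$ on it.

Let $g$ be near $g_0$ and let $u\in\cE$ be small. By \eqref{conf},
\[
w:=d_{e^{2u}g}-d_g=\int_0^1X_{e^{2tu}g}\,u\;dt .
\]
This function is supported in $K$. The linear map $X_g:\cE\to C^2$ depends continuously on $g$, and $\|\cdot\|_*$ is a continuous seminorm. So by \eqref{strict} there are a closed neighbourhood $\cU$ of $g_0$ and constants $r,c,C>0$ such that
\begin{equation}\label{lower}
\|w\|_*\ge3C_1\|w\|_{C^2},\qquad c|u|\le\|w\|_{C^2}\le C|u|\qquad\text{for }g\in\cU,\ |u|\le r .
\end{equation}

\emph{Step 3: counting dimensions.} Let $g\in\cU$ and $0<|u|\le r$, and suppose that $(g,\kappa)$ and $(e^{2u}g,\kappa')$ lie in $\mathcal Z$. If $|\kappa'-\kappa|\le\|w\|_{C^2}$, then \eqref{upper} and \eqref{lower} give
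\[
3C_1\|w\|_{C^2}\le\|w\|_*\le2C_1\|w\|_{C^2}+C_1\big((D+1)\lambda\big)^L\big(2\|w\|_{C^2}\big)^{5/3}.
\]
As $\lambda$ is fixed, this is impossible after we decrease $r$. Hence
\begin{equation}\label{sep}
|\kappa'-\kappa|\ge c|u| .
\end{equation}

Put $S=S'\cap\cU$. Then (1) holds. Let $g$ be any smooth metric, and let $\Lambda=\{u\in\cE:e^{2u}g\in S\}$. For each $u\in\Lambda$ choose $\kappa(u)$ with $(e^{2u}g,\kappa(u))\in\mathcal Z$. By \eqref{sep}, $|\kappa(u)-\kappa(u')|\ge c|u-u'|$ whenever $u,u'\in\Lambda$ and $|u-u'|\le r$. So $\Lambda$ is a countable union of Lipschitz images of subsets of $\R^D$. Since $\dim\cE=D+1$, it has measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
A Riemannian manifold with the same boundary distances as a simple one is itself simple; see \cite[Section 1.2]{Iv}. The exponential maps of the two manifolds at a boundary point then identify them by a diffeomorphism fixing the boundary. So for each $g\in\mathcal N$ there is a smooth simple metric $h$ on $M$ with $d_h=d_g$ that is not isometric to $g$.

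The set of all such pairs $(g,h)$ is a subspace of a separable metrizable space. It is therefore covered by countably many of the neighbourhoods $\cU\times\cV$ of Proposition \ref{local}. Hence $\mathcal N$ is contained in the union of the corresponding countably many closed sets $S$. By property (2), each $S$ has empty interior. So does each closed set $\{u\in C^\infty(M):e^{2u}g\in S\}$. This proves both statements about category.

For the last statement fix one $S$, and choose $m$ with $\cE\subset\cE_m:=\operatorname{span}(e_1,\dots,e_m)$. Write $u=u'+u''$, where $u'=\sum_{i\le m}\xi_ie_i$. Then $u'$ is independent of $u''$ and has a density on $\cE_m$. For each value of $u''$, the closed set $\{u'\in\cE_m:e^{2(u'+u'')}g\in S\}$ meets every translate of $\cE$ in a null set. By Fubini's theorem it is null. So $e^{2u}g\in S$ has probability zero.
\end{proof}

\section{Finsler metrics of finite smoothness}

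We have no analogue of Lemma \ref{stab} for an arbitrary elastic medium. In finite smoothness it can be replaced by the next lemma, which is in the spirit of Bony's paralinearization \cite{Bo}. It says that, in blind codirections, the data are almost twice as smooth as the metric. Let $2n+2\le k<\infty$, and let $\mathcal S^k$ be the space of simple Finsler metrics of class $k$.

\begin{lemma}\label{double}
If a probe is blind for $F\in\mathcal S^k$, then $T_\lambda d_F=O(\lambda^{-m})$ for every $m<2k-2$.
\end{lemma}

\begin{proof}
Let $F_\mu$ be the mollification of $F$ in $z$ at scale $1/\mu$, with a compactly supported kernel whose moments of orders $1,\dots,k$ vanish. Then $F_\mu\to F$ in class $k$, and
\[
|F_\mu-F|_1=O(\mu^{1-k}),\qquad\partial_z^\alpha\partial_v^\beta F_\mu=O(\mu^{\max(|\alpha|-k,0)}).
\]
For large $\mu$ the metric $F_\mu$ is simple, and the probe is blind for it uniformly in $\mu$. Write $\pi_\mu,J_\mu$ for $\pi_{F_\mu},J_{F_\mu}$. Apply Lemma \ref{quad} along the chords of $F_\mu$, and then \eqref{fubini}:
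\begin{equation}\label{para}
T_\lambda d_F=\int_M\int_{S^{n-1}}F\,(\chi\circ\pi_\mu)\,J_\mu\,e^{i\lambda\varphi\circ\pi_\mu}\,dv\,dz+O(\mu^{2-2k}).
\end{equation}

Call a family of maps \emph{tame} if its derivatives of each order $j\ge1$ are $O(\mu^{j-1})$. The geodesic vector fields of the $F_\mu$ are tame on compact subsets of $\{v\ne0\}$. Compositions of tame families are tame. Indeed, a term in the chain rule with outer order $l$ and inner orders $j_1+\dots+j_l=j$ is $O(\mu^{l-1}\mu^{j-l})$. The same count, with induction on $j$, applies to the variational equations of a flow on a bounded time interval. It also applies to a function defined by a uniformly nondegenerate implicit equation.

Consequently the geodesic flows are tame. So are the entry and exit times, the map $\pi_\mu$ and the arclength coordinate, over a neighbourhood of $\supp\chi$. Thus derivatives of order $j$ of $\chi\circ\pi_\mu$, $J_\mu$ and $\partial_v(\varphi\circ\pi_\mu)$ are $O(\mu^j)$. Also $|\partial_v(\varphi\circ\pi_\mu)|\ge c>0$ on the support of the integrand, and all $v$-derivatives of $F$ are bounded. Integrating by parts $L$ times in $v$ shows that the integral in \eqref{para} is $O((\mu/\lambda)^L)$. Take $\mu=\lambda^{1-\epsilon}$ with $\epsilon$ small, and then $L$ large.
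\end{proof}

\begin{theorem}\label{rough}
Let $n\ge3$ and $2n+2\le k<\infty$. There are countably many closed sets $S_i\subset\mathcal S^k$ such that:
\begin{enumerate}
\item if $F\in\mathcal S^k\setminus\bigcup S_i$, then every $\tilde F\in\mathcal S^k$ with $d_{\tilde F}=d_F$ is isometric to $F$ by a $C^{k-1}$ diffeomorphism;
\item for each $i$ and each $F\in S_i$ there are $u\in C^\infty(M)$, arbitrarily small in $C^k$, with $e^uF\notin S_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $k>\nu+2$, we can fix $m$ with $k+\nu<m<2k-2$. Take a probe from the countable family of Proposition \ref{geom} and an integer $R\ge1$. Let $S$ be the set of $F\in\mathcal S^k$ for which the probe is focused and $|T_\lambda d_F|\le R\lambda^{-m}$ for all $\lambda\ge1$. This is the intersection of an open and a closed set, hence a countable union of closed sets. Let $(S_i)$ list all closed sets obtained in this way.

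Suppose $d_F=d_{\tilde F}$ and the metrics are not isometric. Then some probe of the family is focused for $F$ and blind for $\tilde F$. Lemma \ref{double}, applied to $\tilde F$, shows that $F$ lies in one of the sets $S$. This proves (1).

Now let $F\in S$. Choose a real $\beta$ with $\hat\beta(\zeta_0)\ne0$, and put $u=\epsilon\lambda^{-k}\beta_\lambda$. Then $\|u\|_{C^k}\le C\epsilon$ and $\|u\|_{C^1}\le C\epsilon\lambda^{1-k}$. For fixed small $\epsilon$ and large $\lambda$, \eqref{conf} and Lemma \ref{focus} give
\[
|T_\lambda d_{e^uF}|\ge c\,\epsilon\lambda^{-k-\nu}-R\lambda^{-m}-C\lambda^{2-2k}>R\lambda^{-m}.
\]
So $e^uF\notin S$, which proves (2).
\end{proof}

\section{Slowness surfaces}

\subsection{Proof of Theorem \ref{C}}
In this subsection everything is complex. We regard $a$ as a quadratic form on $\Sym^2\C^3$. The biquadratic form
\[
B_a(p,\xi)=p\cdot\Gamma_a(\xi)p=a(p\odot\xi,p\odot\xi)
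\]
is symmetric in $p$ and $\xi$. We also regard it as a symmetric bilinear form on $\Sym^2\C^3$, evaluated at $pp^T$ and $\xi\xi^T$. If $B_a=0$, the quadratic form $a$ vanishes on all $p\odot\xi$. These fill the irreducible cubic hypersurface $\det=0$, so $a=0$. By counting dimensions, $a\mapsto B_a$ is an isomorphism onto the space of symmetric bilinear forms on $\Sym^2\C^3$.

\begin{lemma}\label{generic}
For $a$ outside a proper algebraic subset of $\mathbb A\otimes\C$:
\begin{enumerate}
\item[(G1)] the map $(\xi,\tau)\mapsto\tau^2I-\Gamma_a(\xi)$ on $\C^4\setminus0$ is transverse to the manifolds of symmetric matrices of rank $0$, $1$ and $2$;
\item[(G2)] $B_a$ is nondegenerate on $\Sym^2\C^3$;
\item[(G3)] if $T\in GL_3(\C)$ and $B_a(Tp,\xi)=B_a(p,T\xi)$ for all $p,\xi$, then $T$ is scalar.
\end{enumerate}
\end{lemma}

\begin{proof}
Each condition fails on a constructible set, so it suffices to show that each holds almost everywhere. This is clear for (G2). For $\xi\ne0$ the map $p\mapsto p\odot\xi$ is injective, so $a\mapsto\Gamma_a(\xi)$ maps onto the symmetric matrices. At $\xi=0$ the matrix $\tau^2I$ is invertible. So (G1) follows from parametric transversality.

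The identity in (G3) says that $R=\Sym^2T$ is self-adjoint for $B_a$. Let $m$ be the largest dimension of an eigenspace of $R$. Then $\Sym^2\C^3$ is a direct sum of $m$ cyclic subspaces, with generators $x_j$ and dimensions $n_1\ge\dots\ge n_m\ge1$ that add up to $6$. A symmetric form $B$ for which $R$ is self-adjoint is determined by the numbers $B(x_i,R^lx_j)$ with $i\le j$ and $0\le l<n_j$. So these forms make up a space of dimension at most $\sum_jjn_j$. This sum is at most $12$ if $m\le3$, and at most $13$ if $m=4$.

Since $\dim PGL_3=8$, the matrices $T$ with $m\le3$ account for a set of $a$ of dimension at most $20$. The eigenvalues of $R$ are the products $t_it_j$, $i\le j$, of those of $T$. So $m\ge4$ forces the eigenvalues of $T$ to be proportional to $(1,1,-1)$ or $(1,1,1)$. Modulo scalars, such $T$ form finitely many conjugacy classes, each of dimension at most $6$. In the first case $m\le4$. In the second case, scale a nonscalar $T$ to be unipotent, and choose independent $v_1,v_2$ with $Tv_1=v_1$ and $Tv_2=v_1+v_2$. Then $(R-I)^2v_2^2=2v_1^2\ne0$, so $R$ has a Jordan block of size at least $3$, and again $m\le4$. These $T$ account for a set of $a$ of dimension at most $13+6=19$. Both bounds are less than $21$.
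\end{proof}

Let $a$ satisfy (G1)--(G3), and let $A\in GL_3(\C)$. Put $\bM=\tau^2I-\Gamma_a(A\xi)$ and $P=\det\bM$. Let $\mathcal I\subset\C[\xi,\tau]$ be the ideal generated by the $2\times2$ minors of $\bM$. Let $\mathcal J$ be the ideal generated by the partial derivatives of $P$.

The rank strata in (G1) have codimensions $6$, $3$ and $1$. So on $\mathbb P^3$ the matrix $\bM$ never vanishes, it has rank one at only finitely many points, and $dP\ne0$ at all other points. Near a point of rank one, take the Schur complement with respect to a nondegenerate line. Its three entries $u,v,w$ have independent differentials, by (G1). Locally $\mathcal I=(u,v,w)$, and $P$ is a unit times $uw-v^2$. So locally $\mathcal J=(u,v,w)$ as well. Thus $\mathcal I$ and $\mathcal J$ define the same finite subscheme of $\mathbb P^3$. In particular $P$ is irreducible, since two factors would vanish together on a curve, on which $dP=0$.

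Now suppose that $\tilde\bM=\tau^2I-\Gamma_{\tilde a}(\xi)$ also has determinant $P$. Let $\tilde{\mathcal I}$ be its ideal of $2\times2$ minors. The formula $dP=\tr(\adj\tilde\bM\,d\tilde\bM)$ gives $\mathcal J\subset\tilde{\mathcal I}$. So $\tilde{\mathcal I}$ has codimension at least $3$. We use the following theorem \cite{Jo}: a proper ideal generated by the submaximal minors of a symmetric matrix has grade at most $3$, and if the grade is $3$, then the quotient has a free resolution of length $3$. It follows that $\C[\xi,\tau]/\tilde{\mathcal I}$ has positive depth, so $\tilde{\mathcal I}$ is saturated. Since $\mathcal I$ lies in the saturation of $\mathcal J$, we get $\mathcal I\subset\tilde{\mathcal I}$.

For any symmetric $3\times3$ matrix $\Gamma$,
\begin{equation}\label{adj}
\adj(\tau^2I-\Gamma)=\tau^4I+\tau^2\big(\Gamma-(\tr\Gamma)I\big)+\adj\Gamma .
\end{equation}
If a symmetric matrix $X$ satisfies $\tr(X\adj\bM)=0$ identically, then $\tr X=0$ and $\tr(X\Gamma_a(A\xi))=0$ for all $\xi$. By (G2), $X=0$. So the six entries of $\adj\bM$ are linearly independent quartics. They lie in the degree four part of $\tilde{\mathcal I}$, which is spanned by the six entries of $\adj\tilde\bM$. Hence
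\[
\adj\tilde\bM=\Phi(\adj\bM)\qquad\text{for some }\Phi\in GL(\Sym^2\C^3).
\]

For any $p\neq0$, the three quadratic equations $\bM p=0$ have a solution in $\mathbb P^3$. If $p$ lies outside the finitely many two-dimensional kernels, then $\bM$ has rank two at this solution. There $\adj\bM$ is a nonzero multiple of $pp^T$, and $\adj\tilde\bM$ has rank at most one because $P=0$. By continuity, $\Phi$ maps matrices of rank one to matrices of rank one. So it induces an automorphism of the Veronese surface, which is isomorphic to $\mathbb P^2$. Therefore $\Phi(X)=OXO^T$ for some $O\in GL_3(\C)$. Comparing the coefficients of $\tau^4$ and $\tau^2$ in \eqref{adj}, we find
\[
OO^T=I,\qquad\Gamma_{\tilde a}(\xi)=O\,\Gamma_a(A\xi)\,O^T .
\]
Hence $B_a(p,AO\xi)=B_{\tilde a}(Op,O\xi)$ is symmetric in $p$ and $\xi$. By (G3), $AO=cI$. So $A^TA=c^2I$. If $A=I$, then $O=\pm I$, so $\Gamma_{\tilde a}=\Gamma_a$ and $\tilde a=a$. This proves Theorem \ref{C}.\qed

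\subsection{The $qP$ branch}
We return to real tensors. For a transversely isotropic tensor put $s=(e\cdot\xi)^2$ and $r=|\xi|^2-s$. The eigenvalues of $\Gamma_a(\xi)$ are $a_{66}r+a_{55}s$ (the $qSH$ wave) and $\frac12(Q\pm\sqrt\Delta)$ (the $qP$ and $qSV$ waves), where
\[
Q=(a_{11}+a_{55})r+(a_{33}+a_{55})s,\qquad\Delta=\big((a_{11}-a_{55})r+(a_{33}-a_{55})s\big)^2-4E^2rs ;
\]
see \cite{HUV,Z1}. Call the tensor \emph{admissible} if it is positive definite, $a_{11},a_{33}>a_{55}$, and its largest eigenvalue has multiplicity one for all $\xi\neq0$. Positivity gives $a_{66}<a_{11}$, so $G_a=\frac12(Q+\sqrt\Delta)$. Also $a_{13}+a_{55}\ne0$, since otherwise $\Delta$ would vanish at some real $\xi\ne0$.

\begin{lemma}\label{point}
Let $A\in GL_3(\R)$, and suppose $G_{\tilde a}(\xi)=G_a(A\xi)$ for all $\xi\in\R^3$. Assume one of the following:
\begin{enumerate}
\item $a$ satisfies (G1)--(G3);
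\item $a$ and $\tilde a$ are admissible transversely isotropic tensors, and $E^2\ne0$ for $a$.
\end{enumerate}
Then $A^TA$ is scalar. If $A=I$, then $\tilde a=a$ in case (1), and the axes and $a_{11},a_{33},a_{55},E^2$ agree in case (2).
\end{lemma}

\begin{proof}
(1) The polynomials $P_{\tilde a}(\xi,\tau)$ and $P_a(A\xi,\tau)$ are monic of degree six in $\tau$, and they have a common root for each real $\xi$. So their resultant vanishes identically, and they have a common factor. The second is irreducible, so they are equal. Now apply Theorem \ref{C}.

(2) Let $r,s,Q,\Delta$ denote the polynomials of $a$ composed with $A$. As a binary form in $r$ and $s$, $\Delta$ has discriminant $-16E^2(a_{13}+a_{55})^2\ne0$. So it is a constant multiple of $(r-\mu_1s)(r-\mu_2s)$, with distinct nonzero $\mu_1,\mu_2\in\C$. Both factors are nondegenerate ternary quadratic forms, hence irreducible. So $\Delta$ is not the square of a rational function. Squaring the identity $Q-\tilde Q+\sqrt\Delta=\sqrt{\tilde\Delta}$ therefore gives $Q=\tilde Q$, and then $\Delta=\tilde\Delta$.

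The polynomial $\tilde\Delta$ is a product of two forms in the span of $\tilde r$ and $\tilde s$. By unique factorization, this span equals that of $r$ and $s$. Its only degenerate members are the multiples of $r$, of rank two, and of $s$, of rank one. So $r=\kappa\tilde r$ and $s=\kappa'\tilde s$. On $\{s=0\}$ the numbers $\frac12(Q\pm\sqrt\Delta)$ are $a_{11}r$ and $a_{55}r$. On $\{r=0\}$ they are $a_{33}s$ and $a_{55}s$. Hence
\[
\tilde a_{11}=\kappa a_{11},\qquad\tilde a_{55}=\kappa a_{55},\qquad\tilde a_{33}=\kappa'a_{33},\qquad\tilde a_{55}=\kappa'a_{55}.
\]
Thus $\kappa=\kappa'$ and $|A\xi|^2=r+s=\kappa|\xi|^2$. If $A=I$, then $\kappa=1$. In that case $s=\tilde s$ gives equality of the axes, and $\Delta=\tilde\Delta$ gives equality of $E^2$.
\end{proof}

\section{Proof of Theorem \ref{B}}

The spaces $\mathcal A^k$ and $\mathcal T^k$ are Baire spaces, and $a\mapsto F_a$ maps each of them continuously to $\mathcal S^k$. Each is stable under $a\mapsto e^{-2u}a$ for $u$ small in $C^k$, and $F_{e^{-2u}a}=e^uF_a$. By Theorem \ref{rough}(2), the preimage of each $S_i$ is closed and nowhere dense.

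Fix a dense sequence $(z_j)$ in $M$. In $\mathcal A^k$, the condition that $a(z_j)$ lies outside the algebraic set of Lemma \ref{generic} is open and dense. In $\mathcal T^k$, the condition $E^2(z_j)\ne0$ is open and dense. So the fields that satisfy the relevant condition for all $j$, and for which $F_a\notin\bigcup S_i$, form a residual set. Let $a$ be such a field, and let $\tilde a$ have the same $qP$ travel times.

By Theorem \ref{rough}(1), there is a $C^{k-1}$ diffeomorphism $\psi$ of $M$, fixing $\partial M$, such that
\[
G_{\tilde a(\psi(z))}(\xi)=G_{a(z)}\big(D\psi(z)^T\xi\big).
\]
By Lemma \ref{point}, $D\psi$ is conformal at every $z_j$, and hence everywhere. By Liouville's theorem, $\psi$ is a M\"obius transformation. At each boundary point, $D\psi$ is conformal, fixes the tangent plane pointwise, and preserves the inward side. So $D\psi=I$ on $\partial M$. The differential of a M\"obius transformation that is not affine takes each value at most twice. So $\psi$ is affine, and hence the identity. Lemma \ref{point} with $A=I$ now gives the asserted equalities at each $z_j$. By continuity they hold on $M$.

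It remains to determine $a_{66}$ in part (2). We adapt Croke's volume argument for conformal metrics \cite{Cr}. Let $g$ and $\tilde g$ be the $qSH$ metrics, dual to $a_{66}r+a_{55}s$ and $\tilde a_{66}r+a_{55}s$. Put $\varrho=a_{66}/\tilde a_{66}$. Then $d\mathrm{vol}_{\tilde g}=\varrho\,d\mathrm{vol}_g$. For a $g$-unit vector $v$ with component $v_\perp$ orthogonal to the axis,
\begin{equation}\label{concave}
|v|_{\tilde g}=\big(1+(\varrho-1)|v_\perp|_g^2\big)^{1/2}\le1+\tfrac12(\varrho-1)|v_\perp|_g^2 ,
\end{equation}
with equality only if $(\varrho-1)v_\perp=0$.

Santal\'o's formula writes the Liouville measure on the unit sphere bundle of $g$ as $dt\,d\sigma(q)$, where the measure $\sigma$ on $Y$ is determined by $d_g$. Since $d_g=d_{\tilde g}$, the two volumes agree, so $\int(\varrho-1)\,d\mathrm{vol}_g=0$. The mean of $|v_\perp|_g^2$ on each unit sphere is $2/3$. Hence the right side of \eqref{concave} has mean $1$. The $\tilde g$-length of each $g$-chord is at least $d_{\tilde g}=d_g$, so by Santal\'o's formula the left side has mean at least $1$. Therefore equality holds everywhere in \eqref{concave}, and $\varrho=1$.\qed

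\end{document}
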